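\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}\newcommand{\E}{\mathcal E}\newcommand{\G}{\mathcal G}
\newcommand{\CC}{\mathcal C}\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\av}[1]{\langle #1\rangle_D}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Area}{Area}\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Red}{Red}\DeclareMathOperator{\Jac}{Jac}

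\begin{document}

\title{Volumes of Prym eigenform loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the volumes, the Prym Lyapunov exponents and the Siegel--Veech
constants of movable saddle connections for the Prym eigenform loci of
non-square discriminant in all strata.

In all strata but two, the volume is proportional to the Euler characteristic
of a Hilbert modular surface and the other invariants are independent of the
discriminant. The exceptions are the principal strata in genus three and five.
In genus five the deviation is measured by the central values of the twisted
$L$-functions of Ramanujan's $\Delta$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Prym eigenform loci, discovered by McMullen \cite{McM06}, are the basic examples
of non-arithmetic orbit closures of flat surfaces. They parametrize flat surfaces
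$(X,\omega)$ with an involution $J$ whose Prym variety is an abelian surface with
real multiplication by a quadratic order $\mathcal O_D$, with $\omega$ as an
eigenform. They occur in genus two to five and lie over twenty strata of quadratic
differentials on $X/J$. Throughout the paper $D$ is not a square.

The invariants of these loci have been computed one stratum at a time. Bainbridge
treated genus two \cite{Bai07,Bai10} and M\"oller the Teichm\"uller curves in
$\Prym(4)$ and $\Prym(6)$ \cite{Mol14}. Recently Nguyen computed the volumes and
the Siegel--Veech constants of saddle connections joining the two zeros in
$\Prym(2,2)^{\rm odd}$, and showed that these constants do not depend on $D$
\cite{Ng25,Ng26}. In \cite[Section~1.3]{Ng25} he raises the question for the other
Prym eigenform loci, for instance those in $\Prym(2,1,1)$. We treat all twenty
strata. It turns out that the pattern of the known cases persists in exactly
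eighteen of them.

\medskip
A \emph{Prym locus} $\M$ is the locus of canonical double covers $(X,J,\omega)$ of
a connected component of one of these strata. The Prym variety has a polarization
of type $(1,n)$, where $n=2$ if $X$ has genus three and $n=1$ otherwise. Real
multiplication by $\mathcal O_D$ comes with a residue $r \bmod 2n$ such that
$r^2\equiv D \bmod 4n$. We fix $r$ and suppress it from the notation; there is a
choice only if $n=2$ and $D\equiv1\bmod 8$. We write $X_D$ for the corresponding
Hilbert modular surface and $\M_D\subset\M$ for the eigenform locus. The
anti-invariant part of $H^1(X,\R)$ has Lyapunov exponents $\pm1,\pm\lambda$.
Volumes are normalized in Section~\ref{sec:families}.

\begin{theorem}\label{thm:nonvarying}
Let $\M$ be a Prym locus other than the principal strata $\Prym(1^4)$ and
$\Prym(1^8)$. Then for every non-square discriminant $D$
\[
\vol(\M_D)=\frac{C_n}{\pi^2}\,\chi(X_D)\vol(\M),\qquad C_1=1080,\quad C_2=216 .
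\]
Moreover $\lambda(\M_D)=\lambda(\M)$ and $c_{\rm area}(\M_D)=c_{\rm area}(\M)$.
\end{theorem}

The volumes of the ambient strata are known, see \cite{Gou16} for their values in
a different normalization. The two remaining strata require some notation. Let
$\nu(e,m)$ be the number of subgroups of index $m$ in $\Z^2$ that are not
contained in $p\Z^2$ for any prime $p\mid e$. For a polynomial $f(u)$ we put
\[
\av{f}=\frac{\sum_e \nu\bigl(e,\tfrac{D-e^2}{4n}\bigr)\,f\bigl(e/\sqrt D\bigr)}
{\sum_e \nu\bigl(e,\tfrac{D-e^2}{4n}\bigr)}\,,
\]
where both sums run over $e\equiv r\bmod 2n$ with $e^2<D$. If $D$ is fundamental,
the weight $\nu(e,m)$ in these sums is just the divisor sum $\sigma_1(m)$.

\begin{theorem}\label{thm:principal}
For $\M=\Prym(1^4)$ we have
\[
\vol(\M_D)=\frac{\pi^2}{2}\chi(X_D)\bigl(7-\av{u^2}\bigr),\qquad
\lambda(\M_D)=\frac{3-\av{u^2}}{7-\av{u^2}}\,.
\]
For $\M=\Prym(1^8)$ we have
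\[
\vol(\M_D)=\frac{\pi^2}{64}\chi(X_D)\bigl(101-5\av{u^4}\bigr),\qquad
\lambda(\M_D)=\frac{37-5\av{u^4}}{101-5\av{u^4}}\,.
\]
\end{theorem}

The table in the appendix shows that both exponents do vary. In genus five the
variation is governed by the cusp form
$\sum\delta(m)q^m=q-56q^4+120q^5-240q^8+\cdots$ of weight $13/2$ that corresponds
to $\Delta$ under the Shimura correspondence \cite{KZ81}.

\begin{cor}\label{cor:delta}
For $\M=\Prym(1^8)$ and a fundamental discriminant $D$,
\[
\frac{\vol(\M_D)}{\pi^2}=\frac{11}{7}\,\chi(X_D)+\frac{\delta(D)}{20160\,D^2}\,.
\]
We have $\lambda(\M)=4/11$, and $\lambda(\M_D)=4/11$ if and only if
$L(\Delta\otimes\chi_D,6)=0$.
\end{cor}

We call a saddle connection \emph{movable} if it joins two distinct zeros that are
not both fixed by $J$. These are the saddle connections whose holonomy is not
determined by the absolute periods. A \emph{configuration} $\CC$ records the
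topological type of such a saddle connection together with those that are
generically parallel to it, see Section~\ref{sec:collapse}. We write $c_\CC$ for
its Siegel--Veech constant.

\begin{theorem}\label{thm:SV}
For every Prym locus $\M$, every configuration $\CC$ of movable saddle connections
and every non-square $D$,
\[
c_\CC(\M_D)\vol(\M_D)=\frac{C_n}{\pi^2}\,\chi(X_D)\,c_\CC(\M)\vol(\M).
\]
In particular $c_\CC(\M_D)=c_\CC(\M)$ unless $\M$ is $\Prym(1^4)$ or $\Prym(1^8)$.
\end{theorem}

If $\M_D$ is disconnected, then $\lambda$, $c_{\rm area}$ and $c_\CC$ denote the
averages over its components, weighted by volume. In $\Prym(2,2)^{\rm odd}$ and
$\Prym(2,1,1)$ it is connected by \cite{LN18}. We do not consider square
discriminants or the unweighted count of cylinders.

\medskip
We now outline the proofs. Suppose that $\omega$ has $k$ pairs of zeros exchanged
by $J$. They define $k$ points on the Prym variety, and integrating over their
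positions gives a closed current $T_D$ on $X_D$. The volume and the exponent are
intersection numbers of $T_D$ with the two foliation classes
(Section~\ref{sec:families}). This extends the use of currents in
\cite{Bai07,Ng25}. The main point is that the classes of all the $T_D$ come from
one class of degree two with coefficients in the local systems $V_{j,j}$,
$j\le k$, on the moduli space of abelian surfaces (Section~\ref{sec:class}). For
$n=1$, a theorem of Petersen \cite{Pet15} shows that $V_{j,j}$ does not contribute
when $1\le j\le3$. The only stratum with $k=4$ is $\Prym(1^8)$.

In genus three and in $\Prym(1^8)$ we cut out the zeros of $\omega$ by a theta
function and its derivative in an eigendirection (Section~\ref{sec:theta}). Such
derivatives were used for Teichm\"uller curves by M\"oller \cite{Mol14} and by
M\"oller and Torres-Teigell \cite{MT20}, who found that a correction along the
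reducible locus makes the invariants of the Gothic curves vary. In our situation
the correction comes from curves with a double elliptic component, and it is a
polynomial in the area of that component (Section~\ref{sec:principal}).
Siegel--Veech constants are reduced to volumes in Section~\ref{sec:collapse}, and
the constants of proportionality are found by letting $D\to\infty$ in
Section~\ref{sec:final}.

\section{Prym families and Hilbert modular surfaces}\label{sec:families}

In this section we fix the normalizations and express the volume and the Lyapunov
exponent of $\M_D$ as intersection numbers on $X_D$.

All moduli spaces are orbifolds, and integrals weight a point by the inverse of
the order of its automorphism group. When we choose line bundles, labelings or
resolutions, we pass to finite covers that are manifolds and divide by the degree.
Cohomology is taken with real coefficients.

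\subsection{Prym loci and Prym families}

The non-empty strata with two-dimensional Prym variety, ordered by the genus of
$X$, have the signatures
\begin{align*}
g=2:\quad &(1,-1^5),\ (2,-1^6),\\
g=3:\quad &(3,-1^3),\ (1,1,-1^2),\ (4,-1^4),\ (2,1,-1^3),\ (2,2,-1^4),\\
g=4:\quad &(5,-1),\ (6,-1^2),\ (4,1,-1),\ (3,2,-1),\ (2,1,1),\\
&(4,2,-1^2),\ (2,2,1,-1),\ (2,2,2,-1^2),\\
g=5:\quad &(8),\ (6,2),\ (4,4),\ (4,2,2),\ (2,2,2,2).
\end{align*}
The number $k$ of pairs of zeros of $\omega$ exchanged by $J$ is the number of
even entries. Thus $(n,k)=(2,2)$ for $\Prym(1^4)$ and $(n,k)=(1,4)$ for
$\Prym(1^8)$. In all other cases either $n=1$ and $k\le3$, or $n=2$ and $k\le1$.

For the Siegel--Veech constants we also need disconnected surfaces. Consider
tuples $(X,J,\omega,Z)$, where $X$ is a compact, possibly disconnected Riemann
surface with an involution $J$, the holomorphic one-form $\omega$ is
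anti-invariant and non-zero on each component, and $Z$ is a finite $J$-invariant
set that contains the zeros and meets each component. We require that the space
$F$ of anti-invariant holomorphic one-forms has dimension two. A \emph{Prym family
of type $(n,k)$} is a connected, finite, unramified, $\C^*$-equivariant cover $\M$
of a component of a stratum of such tuples, together with flat choices of
\begin{itemize}
\item[i)] a lattice $\Lambda\subset H_1^-(X,\Q)$ on which a positive multiple
$\Theta$ of the intersection form has type $(1,n)$, and
\item[ii)] classes $\gamma_1,\dots,\gamma_k\in H_1^-(X,Z;\Q)/\Lambda$ that give a
basis modulo $H_1^-(X,\Q)$.
\end{itemize}
The abelian surface $A=F^*/\Lambda$ is polarized by $\Theta$, and integration over
$\gamma_i$ defines a point $p_i\in A$. A Prym locus is a Prym family: $Z$ is the
set of zeros, $\Lambda$ is the projection of $H_1(X,\Z)$, and $\gamma_i$ is a path
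joining the two zeros of the $i$-th pair. In this case $A$ is the quotient of
$\Jac(X)$ by the image of $\Jac(X/J)$, that is, the dual of the Prym variety.

Put $H=H^1_-(X,\R)$. The class $[\omega]$ and the periods
$\zeta_i=\int_{\gamma_i}\omega$ identify $\M$ locally with $H_\C\times\C^k$. We use
the symplectic volume of the intersection form for the real and imaginary parts of
$[\omega]$ and Lebesgue measure for the $\zeta_i$. Calling the product measure
$\mu$, we put
\begin{equation}\label{eq:defvol}
\vol(\M)=2\dim_\C(\M)\cdot\mu\{\Area\le1\}.
\end{equation}
The zeros in a Prym locus are not labeled. For $\Omega\M_2(2)$ this is the usual
volume $\pi^4/120$ of \cite{EMZ03}.

Let $\Gamma=\Sp(\Lambda)$, let $Y=\Gamma\backslash\HH_2$ be the moduli space of
$(1,n)$-polarized abelian surfaces and let $\A\to Y$ be the universal family. We
write $\PP F\to Y$ for the bundle of lines in $F$, with the classes
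$\eta_1=c_1(\C\omega)$ and $\eta_2=c_1(F/\C\omega)$. We fix a smooth partial
compactification $\hM$ of $\PP\M=\M/\C^*$ such that $(A,\C\omega)$ and the $p_i$
extend to morphisms
\[
\varphi\colon\hM\to\PP F,\qquad p_i\colon\hM\to\A,\qquad\text{with $\varphi$ proper.}
\]
Over $\HH_2$ the family $\A$ is real analytically a product with
$\Lambda_\R/\Lambda$. Hence every $c\in\wedge^2H$ defines locally a closed
two-form on $\A$, which we call \emph{flat} and also denote by $c$.

\subsection{Real multiplication}

Consider the lattice of endomorphisms $v=2S-\frac12\tr S$, where $S$ runs over the
self-adjoint endomorphisms of $\Lambda$. Each $v^2$ is a scalar. Proper actions of
$\mathcal O_D$ correspond to primitive vectors $v$ with $v^2=D$. If $n=2$, then
$S$ acts on $\Lambda^\vee/\Lambda\cong(\Z/2)^2$ by a scalar $s$, and the residue
of $v$ is $r=2s-\frac12\tr S\bmod4$. If $n=1$ it is $r=D\bmod 2$.

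Let $H=H_+\oplus H_-$ be the decomposition into the eigenspaces of $v$ for
$\pm\sqrt D$. We define $X_D\subset\PP F$ and $\M_D\subset\M$ by the condition that
$[\omega]\in H_+\otimes\C$ for some primitive $v$ with invariants $(D,r)$. Then
$H_+$ and its orthogonal complement $H_-$ are Hodge substructures, so $v$ is an
endomorphism of $A$. It is determined by $\omega$. Thus $X_D$ is a closed
submanifold of codimension two, each of whose components is the quotient of
$\HH^2$ by a group commensurable with a Hilbert modular group. Since the condition
is linear in period coordinates, $\PP\M\to\PP F$ is transversal to $X_D$. Since
$D$ is not a square, $H_+$ and its Galois conjugate span $H$, and so
\begin{equation}\label{eq:injective}
\text{on $X_D$ no non-zero class in $\Lambda_\Q$ has vanishing $\omega$-period.}
\end{equation}
We define $\vol(\M_D)$ by \eqref{eq:defvol}, with $H_+$ in place of $H$.

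In the coordinates $\tau_j=x_j+iy_j$ of $\HH^2$ we represent $\eta_j$ by its
curvature form $dx_j\wedge dy_j/4\pi y_j^2$. As usual, $\chi(X_D)$ is the orbifold
Euler characteristic for which the automorphism $-1$ is ignored. Hence
$\int_{X_D}\eta_1\wedge\eta_2=\chi(X_D)/8$.

\subsection{Volumes as intersection numbers}

Along $X_D$ the element
\[
a=\frac{\operatorname{Re}\omega\wedge\operatorname{Im}\omega}{\Area(X,\omega)}\in\wedge^2H_+
\]
is locally constant, so it is a global flat form on $\A|_{X_D}$. Scale $\omega$ to
have coordinates $(1,\tau_1)$ in a symplectic basis of $H_+$ and write the
$\omega$-period of a point of $A$ as $\zeta=b_1+b_2\tau_1$ with real $b_1,b_2$. Then
\begin{equation}\label{eq:a}
a=db_1\wedge db_2=\frac{i}{2y_1}(d\zeta-b_2d\tau_1)\wedge\overline{(d\zeta-b_2d\tau_1)}
\end{equation}
is a semi-positive $(1,1)$-form. Therefore the \emph{volume current}
\[
T_D=\varphi_*\bigl([\overline{\PP\M_D}]\wedge p_1^*a\wedge\dots\wedge p_k^*a\bigr),
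\]
with the closure taken in $\hM$, is a closed positive $(1,1)$-current on $X_D$.

\begin{lemma}\label{lem:cusps}
There are closed forms $\eta_1^c,\eta_2^c$ with compact support on $X_D$ such that
$\int\eta_j\wedge T=\int\eta_j^c\wedge T$ for every closed positive $(1,1)$-current
$T$.
\end{lemma}

\begin{proof}
Near a cusp, the function $\ell=\log(y_1y_2)$ and the forms
$\alpha_j=dx_j/4\pi y_j$ are invariant under the stabilizer, and
$d\alpha_j=\eta_j$. Let $\rho$ be a smooth function that increases from $0$ to $1$
on $[0,1]$ and put $\rho_R=\rho(\ell-R)$ near each cusp. For large $R$ the closed
form
\[
\eta_j^R=\eta_j-d(\rho_R\alpha_j)=(1-\rho_R)\eta_j+\rho'(\ell-R)\,\alpha_j\wedge d\ell
\]
has compact support, and $\int\eta_j^R\wedge T$ does not depend on $R$. The form
$(\alpha_1+\alpha_2)\wedge d\ell$ is a positive multiple of
$i\partial\ell\wedge\bar\partial\ell$. Adding the equations for $j=1,2$ thus shows
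that the mass $\int(\eta_1+\eta_2)\wedge T$ is finite. As $\alpha_j\wedge d\ell$
is bounded in the Poincar\'e metric, dominated convergence gives
$\int\eta_j^R\wedge T\to\int\eta_j\wedge T$.
\end{proof}

We write $\eta_j\cdot T$ for the pairing of $\eta_j^c$ with a class
$T\in H^2(X_D)$. In particular $\eta_j\cdot\eta_j=0$ and
$\eta_1\cdot\eta_2=\eta_2\cdot\eta_1=\chi(X_D)/8$.

\begin{prop}\label{prop:integrals}
For every Prym family $\vol(\M_D)=8\pi^2\,\eta_1\cdot T_D$. For a Prym locus
moreover $\lambda(\M_D)=(\eta_2\cdot T_D)/(\eta_1\cdot T_D)$.
\end{prop}

\begin{proof}
Write the period coordinates of $\M_D$ as $w\cdot(1,\tau_1,\zeta_1,\dots,\zeta_k)$.
The area is $|w|^2y_1$ and the Jacobian is $|w|^{2k+2}$. Its integral over
$|w|^2y_1\le1$ is $\pi/((k+2)y_1^{k+2})$. By \eqref{eq:defvol} and \eqref{eq:a} the
induced measure on $\PP\M_D$ is $8\pi^2\eta_1\wedge\prod p_i^*a$.

The $\SL_2(\R)$-orbits in $\PP\M_D$ are the leaves on which the coordinates
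$b_1,b_2$ of all the $p_i$ are constant. So the density of
$\eta_2\wedge\prod p_i^*a$ with respect to $\eta_1\wedge\prod p_i^*a$ is the ratio
of $\eta_2$ to $\eta_1$ along these leaves. By the Kontsevich--Forni formula for
the invariant subbundle $H_-$, the average of this ratio is $\lambda$, see
\cite{FMZ14} and \cite[Section~15]{Bai07}.
\end{proof}

\section{The reducible locus and divisor sums}\label{sec:red}

The averages $\av{f}$ enter through the \emph{reducible locus} $\Red\subset Y$ of
polarized products $E_1\times E_2$ with $\Theta\cdot E_1=n$ and $\Theta\cdot E_2=1$.
In this section we compute its intersection with $X_D$ and prove the identities
for divisor sums that we need.

On such a product a primitive $v$ with invariants $(D,r)$ has the form
\[
v=\begin{pmatrix}e&2\psi\\2n\hat\psi&-e\end{pmatrix},\qquad D=e^2+4n\deg\psi,\qquad
e\equiv r\bmod 2n,
\]
where $\psi\colon E_2\to E_1$ is an isogeny and no prime divides both $e$ and
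$\psi$. The preimage of $\Red$ in $X_D$ is a disjoint union of smooth curves $P$.
It is reduced, since distinct totally geodesic hypersurfaces of $\HH_2$ meet
transversally. We put $u_P=e/\sqrt D$. For $n=1$ this number is defined only up to
sign, because the factors can be exchanged. The projector onto $H_+$ is
$(1+v/\sqrt D)/2$, so the two factors carry the fractions $(1+u_P)/2$ and
$(1-u_P)/2$ of the area of $\omega$.

\begin{lemma}\label{lem:red}
Let $f$ be a polynomial, assumed to be even if $n=1$. Then for $j=1,2$
\[
\sum_P f(u_P)\ \eta_j\cdot[P]=\kappa_n\,\frac{\chi(X_D)}{8}\,\av f,\qquad
\kappa_1=5,\quad\kappa_2=2 .
\]
\end{lemma}

\begin{proof}
For given $e$ the isogenies $\psi$ form a cover of degree $\nu(e,\deg\psi)$ of the
moduli space of elliptic curves, on which $\eta_1$ and $\eta_2$ both restrict to
the Hodge form. Hence the left side is $\av f$ times its value for $f=1$. The locus
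$\Red$ is the divisor of a modular form of weight $\kappa_n$ with a character,
namely the product of the ten even theta constants for $n=1$ and the form
$\Delta_2$ of \cite{GN98} for $n=2$. So $\sum[P]=\kappa_n(\eta_1+\eta_2)$.
\end{proof}

The Hodge form has integral $1/24$. The proof therefore also shows that
$\chi(X_D)$ is the denominator of $\av f$ divided by $30$ for $n=1$ and by $6$ for
$n=2$.

\begin{lemma}\label{lem:sums}
For $n=2$ we have $\av u=0$. For $n=1$ we have $\av{u^2}=1/5$ and, if $D$ is
fundamental,
\[
\av{21u^4-14u^2+1}=-\frac{\delta(D)}{75\,D^2\chi(X_D)}\,.
\]
\end{lemma}

\begin{proof}
Replacing $\nu$ by $\sigma_1$ in the numerator of $\av f$ amounts to including the
imprimitive vectors, that is, to adding the numerators for the discriminants
$D/l^2$. By induction it suffices to prove $\av u=0$ and $\av{5u^2-1}=0$ with
$\sigma_1$ as weight.

Let $n=2$. For even $D$ use the symmetry $e\mapsto-e$. For odd $D$ we adapt an
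argument from \cite[Section~7]{MT20}. Take the logarithmic derivative of Jacobi's
identity
\[
q^{1/8}\prod_{m\geq1}(1-q^m)^3=\sum_{e\equiv1\bmod4}e\,q^{e^2/8}.
\]
It shows that the product of this series with $\sum\sigma_1(m)q^m$ involves only
powers $q^{D/8}$ with $D$ a square. This is the claim.

Let $n=1$, and consider $\vartheta=\sum q^{e^2}$ and the quasimodular form
$G=-\frac1{24}+\sum\sigma_1(m)q^{4m}$. For $j\geq1$ the Rankin--Cohen bracket
$[G,\vartheta]_j$ becomes modular of weight $5/2+2j$ after subtracting a multiple
of the $(j+1)$-st derivative of $\vartheta$ (compare \cite{KK06}). To see this,
take the $(j+1)$-st bracket of $\Delta(4\tau)^t$ and $\vartheta$, divide by
$t\Delta(4\tau)^t$ and let $t\to0$. The resulting form lies in Kohnen's plus space
and has no constant term. So it is zero for $j=1$ and a multiple of
$\sum\delta(m)q^m$ for $j=2$, see \cite{KZ81}. Up to a constant, its coefficient at
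a non-square $D$ is $\sum_e\sigma_1(\frac{D-e^2}4)\,Q_j$, where $Q_1=5e^2-D$ and
$Q_2=21e^4-14e^2D+D^2$. Comparing at $D=5$ shows that the second sum is
$-\frac25\delta(D)$.
\end{proof}

\section{Zeros of one-forms and derivatives of theta functions}\label{sec:theta}

In genus three and five the curves $X$ move in a complete linear system on $A$.
The goal of this section is a formula for the class swept out by the zeros of
$\omega$, including the contributions of non-reduced curves.

\subsection{The linear systems}

For $n=2$ put $d=2$ and $\Xi=\Theta$. For $n=1$ put $d=4$ and $\Xi=2\Theta$. In
both cases there is a symmetric line bundle $\LL$ on $\A$, trivial along the zero
section, with $c_1(\LL)=\Xi$ and with a $d$-dimensional space of sections on each
fiber, all of the same parity \cite[Section~4.6]{BL04}. By
Grothendieck--Riemann--Roch the bundle $\E$ of these sections has
\begin{equation}\label{eq:c1E}
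c_1(\E)=-\tfrac d2(\eta_1+\eta_2).
\end{equation}
Let $\B\to\PP F$ be the bundle of lines in $\E$ and $h=c_1(\mathcal O_\B(1))$.
A point of $\B$ consists of $A$, a one-form $\omega$ and a theta function $\theta$,
the last two up to scale. Let $\partial$ be the derivative along the kernel of
$\omega$ and put
\[
W=\{\theta=\partial\theta=0\}\subset\A\times_Y\B .
\]
If $\{\theta=0\}$ is smooth, the fiber of $W$ is the divisor of $\omega$ on this
curve. It consists of $d$ pairs of points $\pm z_i$.

\begin{prop}\label{prop:W}
Let $B$ be a smooth variety mapping to $\B$. Suppose that over the general point of
$B$ the scheme $W$ is finite, with cycle $\sum_i\bigl((z_i)+(-z_i)\bigr)$ for
morphisms $z_i\colon B\to\A$. Then, as classes in $H^2(B,(\wedge^2H)^*)$ evaluated
on $c\in\wedge^2H$,
\[
2\sum_{i=1}^d z_i^*c=(c\cdot\Xi)(2h+\eta_2)-\sum_{G,C}m(G,C)\,(c\cdot C)\,[G].
\]
Here $G$ runs over the prime divisors of $B$, the curve $C$ runs over the
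one-dimensional components of the fiber of $W$ over a general point of $G$, and
$m(G,C)$ is the multiplicity of the pullback of $W$ along $C$.
\end{prop}

\begin{proof}
The fibers of $W$ have dimension at most one, so the pullback of $W$ has pure
codimension two. Its class is therefore $(\Xi+h)(\Xi+h+\eta_2)$. Its components are
the sections $\pm z_i$ and the families of curves $C$ over the divisors $G$.
Multiply by $c$ and integrate over the fibers of $\A$. The flat six-form
$c\wedge\Xi^2$ is zero, so only $(c\cdot\Xi)(2h+\eta_2)$ remains of the product.
\end{proof}

\subsection{Non-reduced curves}

A curve $C$ lies in a fiber of $W$ if and only if it is a multiple component of
$\{\theta=0\}$ or a component on which $\omega$ vanishes. In the second case $C$ is
an elliptic curve. This does not happen over $X_D$, by \eqref{eq:injective}.

\begin{lemma}\label{lem:double}
The non-reduced curves in $|\LL|$ are the following.
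\begin{itemize}
\item[i)] For $d=2$ they exist only over $\Red$. There are four of them, each the
sum of a translate of $E_1$ and twice a translate of $E_2$.
\item[ii)] For $d=4$ there are the doubles of the sixteen symmetric theta divisors,
which form sixteen disjoint sections $\sigma$ of $\B$. Over $\Red$ there are in
addition the curves $f(x)g(y)=0$ on $E_1\times E_2$ for which $f$ or $g$ has a
double zero. They form four lines in each ruling of a quadric, meeting in the
sixteen sections.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases $\Theta\cdot\Xi=4$, so a multiple component $C$ has
$\Theta\cdot C\le2$. If $\Theta\cdot C=2$, then $\Xi=2C$, which forces $d=4$ and $C$
to be a symmetric theta divisor. If $\Theta\cdot C=1$, then $C$ is elliptic by the
Hodge index theorem and splits off as a polarized factor. On a product the sections
of $\LL$ form the tensor product of a two-dimensional space on $E_1$ and a
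$d/2$-dimensional space on $E_2$, and the list follows.
\end{proof}

To compute multiplicities we use coordinates $(x,y)$ on $E_1\times E_2$. The
translations preserving $\LL$ allow us to assume that the double component is
$C=\{x=0\}$. Choose a basis $f_0=x^2+O(x^4)$, $f_1=1+O(x^2)$ of the even theta
functions on $E_1$. Let $\varepsilon$ be a suitable constant multiple of the
off-diagonal entry of the period matrix; it is a local equation for $\Red$. By the
heat equation the nearby points of $\B$ are
\begin{equation}\label{eq:heat}
\theta=\exp(\varepsilon\,\partial_x\partial_y)\bigl(f_0(x)g(y)+f_1(x)\tilde g(y)\bigr),
\end{equation}
where $g\neq0$ and $\tilde g$ are theta functions on $E_2$ and $\tilde g$ is small.
When $\tilde g$ appears in an ideal, it stands for its coefficients in a basis.

If $d=4$ and $g$ also has a double zero, say at $y=0$, choose $g_0,g_1$ like
$f_0,f_1$ and write
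\[
g=g_0+(\alpha+\alpha_0)g_1,\qquad
\tilde g=(\beta+\beta_0)g_0+(\gamma+\gamma_0)g_1 .
\]
The functions $\alpha_0,\beta_0,\gamma_0$ of the period matrix are chosen so that
$\alpha=\beta=\gamma=0$ is the section $\sigma$ through this point. They are
divisible by $\varepsilon^2$, because of the symmetry
$(x,\varepsilon)\mapsto(-x,-\varepsilon)$.

\begin{lemma}\label{lem:ideals}
Suppose that $C$ is a double component on which $\omega$ does not vanish. Then
$m(G,C)$ is the order along $G$ of the following ideal:
\begin{itemize}
\item[i)] the ideal of $\sigma$, if $C$ is an irreducible theta divisor;
\item[ii)] $(\tilde g,\varepsilon^2)$, if $C=\{x=0\}$ and $g$ has simple zeros;
\item[iii)] $(\alpha\varepsilon^2,\beta,\gamma)$, if $C=\{x=0\}$ and $g$ has a
double zero.
\end{itemize}
In the last case the ideal for $\{y=0\}$ is $(\alpha,\beta\varepsilon^2,\gamma)$.
\end{lemma}

\begin{proof}
Near a general point of $C$ the Morse lemma with parameters gives coordinates
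$(x',y)$ with $\theta=x'^2+\Phi(y)$, where $\Phi$ depends holomorphically on the
point of $\B$. On an arc transversal to $G$ with parameter $t$ we have
$\Phi=t^m\cdot\text{unit}$ for general $y$. As $\partial$ is transversal to $C$,
the equation $\partial\theta=0$ reads $x'=O(t^m)$. Hence $m(G,C)=m$. It thus
suffices to write $\Phi$ as a combination of the stated generators whose
coefficients, at the given point of $\B$, are linearly independent functions of $y$.

In case i) write $\theta=\vartheta^2+\theta'$ with $\theta'$ in a complement of
$\C\vartheta^2$. To first order $\Phi$ is the restriction of $\theta'$ to $C$. This
restriction is injective, since $h^0(\Theta)=1$.

In the other cases $\Phi$ is the critical value of \eqref{eq:heat} in $x$. It is
even in $\varepsilon$. The leading terms of $\theta$ are
$x^2g+2\varepsilon xg'+\varepsilon^2g''+\tilde g$, so
\[
\Phi\equiv\tilde g+\varepsilon^2\bigl(g''-g'^2/g\bigr)\mod(\tilde g,\varepsilon^2)^2 .
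\]
If $g$ has a simple zero, the coefficient of $\varepsilon^2$ has a pole, while
theta functions have none. This proves ii). In case iii), $\Phi$ vanishes for
$\alpha=\beta=\gamma=0$ and for $\varepsilon=\beta=\gamma=0$. So
$\Phi=\alpha\varepsilon^2\Phi_1+\beta\Phi_2+\gamma\Phi_3$. At the given point
$\Phi_2=g_0$, $\Phi_3=g_1$ and
$\Phi_1=\partial_\alpha(g''-g'^2/g)=4/y^2+O(1)$, and these are independent.
\end{proof}

\subsection{The Abel--Prym map}\label{sec:abelprym}

A smooth curve $X\in|\LL|$ has genus $d+1$. The one-forms on $X$ are spanned by
those of $A$ and by residues of $(\theta'/\theta)\,dx\wedge dy$. Since all sections
have the same parity, $J=-1$ acts by $-1$ on the former and by $+1$ on the latter.
By the Lefschetz theorem $H_1(X,\Z)$ maps onto $\Lambda$, so $A$ is the abelian
surface attached to $(X,J)$.

Conversely, let $(X,J)$ have a two-dimensional Prym variety. The Abel--Prym map
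embeds $X$ in $A$ with class $\Xi$ if $X$ has genus three \cite[Section~1]{Bar87},
and also if $X$ has genus five and is not hyperelliptic
\cite[Sections~12.2 and~12.5]{BL04}. Exactly $d^2$ translates of this embedding
have their image in $|\LL|$. For each of them $-1$ and $J$ act in the same way on
one-forms, so they agree. The points $p_i$ are the doubles of the zeros of $\omega$
that are not fixed by $J$.

\section{The class of the volume current}\label{sec:class}

In this section we show that for small $k$ the intersection numbers of $T_D$ are
proportional to $\chi(X_D)$. For the type $(2,1)$ we need an extra hypothesis.

Let $n=2$ and let $U\subset\PP F$ be the open set over which $W\to\B$ is finite. By
Lemma~\ref{lem:double} and the remark before it, the complement of $U$ is the union
of the preimage of $\Red$ and a set of codimension at least two. A Prym family of
type $(2,1)$ is \emph{of pencil type} if there is $(m_1,m_2)\in\Q^2\setminus\{0\}$
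with the following property. For each of its points over $U$ there is a curve in
$|\LL|$ for which the fiber of $W$ is $\pm z_1,\pm z_2$ with $z_i=m_ip_1$ in
$A\otimes\Q$. By Section~\ref{sec:abelprym} the loci $\Prym(2,2)^{\rm odd}$ and
$\Prym(2,1,1)$ are of pencil type, with $(m_1,m_2)=(\frac12,\frac12)$ and
$(\frac12,0)$.

\begin{theorem}\label{thm:proportional}
Let $\M$ be a Prym family of type $(1,k)$ with $k\le3$, of type $(2,0)$, or of
pencil type. Then $(\eta_j\cdot T_D)/\chi(X_D)$ does not depend on $(D,r)$, for
$j=1,2$.
\end{theorem}

The assignment $c\mapsto\varphi_*(p_1^*c\wedge\dots\wedge p_k^*c)$ is a homogeneous
polynomial of degree $k$ on $\wedge^2H$, with values in closed currents of degree
two. It defines a class
\[
\mathsf T\in H^2\bigl(\PP F,\Sym^k(\wedge^2H)^*\bigr)
\]
that does not involve $D$. We want to restrict it to $X_D$ and evaluate it on $a$.
For this we have to know that the boundary of $\hM$ does not contribute.

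\begin{lemma}\label{lem:boundary}
At every point of $\hM\setminus\PP\M$, some non-trivial rational linear combination
of a basis of $\Lambda$ and of the $\gamma_i$ has vanishing $\omega$-period.
\end{lemma}

\begin{proof}
Approach the point along an algebraic arc $(X_t,\omega_t,Z_t)$ in $\M$, scaled so
that $\omega_t$ converges to a non-zero form on the limiting abelian surface. After
a base change $(X_t,Z_t)$ has a stable limit $X_0$. The area of $\omega_t$ is
bounded, so $\omega_t$ converges to a form $\omega_0$ on $X_0$ without poles.

Suppose that $\omega_0$ is non-zero on every component. Then the divisor of the
relative form on the total space is supported on the marked sections, so it avoids
the nodes. But a form without poles vanishes at each node as a section of the
dualizing sheaf. Hence $X_0$ is smooth and the arc has a limit in $\PP\M$, contrary
to the assumption.

Let $C$ be a component of $X_0$ along which $\omega_t$ vanishes to the highest
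order $l>0$. Then $t^{-l}\omega_t$ converges to a non-zero meromorphic form
$\omega_C$ on the normalization of $C$. It has a pole at every node and zeros only
at marked points \cite[Theorem~1.3]{BCGGM}. Suppose that all its periods on the
complement of the nodes, relative to the marked points, are zero. Then
$\omega_C=df$ for a function $f$ that vanishes at all marked points. So $f$ is
branched only over $0$ and $\infty$, and $C$ is rational with at most two special
points. This contradicts stability.

A cycle with non-zero $\omega_C$-period gives a class in $H_1(X_t,Z_t)$ whose
period is non-zero for small $t>0$ and tends to zero. Its anti-invariant part is
the required combination.
\end{proof}

\begin{prop}\label{prop:restrict}
For every Prym family, $[T_D]=\mathsf T|_{X_D}(a)$ in $H^2(X_D)$.
\end{prop}

\begin{proof}
The restriction of $\mathsf T$ is computed by replacing $[\hM]$ with the refined
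intersection of $\hM$ and $X_D$ \cite[Chapters~6 and~19]{Ful98}. By transversality
this is $[\overline{\PP\M_D}]$ plus an algebraic cycle supported on
$\varphi^{-1}(X_D)\setminus\PP\M$. Let $Z'$ be a component of the latter. There are
only countably many relations as in Lemma~\ref{lem:boundary}, so one of them holds
on an open subset of $Z'$. By \eqref{eq:injective} it involves some $\gamma_i$. It
thus says that a non-trivial combination of the vectors
$(b_1(p_i),b_2(p_i))\in\R^2$ is constant. By \eqref{eq:a} the form $\prod p_i^*a$
vanishes on this open set, and by analyticity on all of $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proportional}]
Let $V_{j,j}$ be the irreducible representation of $\Sp_4$ of highest weight
$(j,j)$. Then $\wedge^2H=\R\Theta\oplus V_{1,1}$, and $V_{j,j}$ is the space of
harmonic polynomials of degree $j$ on $V_{1,1}$. So $\Sym^k(\wedge^2H)^*$ is a sum
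of copies of $V_{j,j}$ with $j\le k$. Write $\mathsf T=\sum\mathsf T_j$
accordingly. As $\PP F$ is a projective bundle,
\[
H^2(\PP F,V_{j,j})=H^2(\Gamma,V_{j,j})\oplus H^0(\Gamma,V_{j,j})\,\eta_1 .
\]

For both values of $n$ the group $\Gamma$ contains the principal congruence
subgroup of level two of a unimodular lattice. That group has second Betti number
one \cite{LW85}, so $H^2(\Gamma)$ is spanned by $\eta_1+\eta_2$. Hence
$\mathsf T_0(c)=I_1(c)\eta_1+I_2(c)\eta_2$ for invariant polynomials $I_1,I_2$.
These are polynomials in $c\cdot\Theta$ and $c\cdot c$. Now $a\cdot a=0$, and
$a\cdot\Theta$ depends only on the ratio of $\Theta$ to the intersection form. So
$I_1(a)$ and $I_2(a)$ are independent of $(D,r)$. It remains to show that the other
$\mathsf T_j$ do not contribute.

Let $n=1$. By \cite[Theorem~2.1]{Pet15} and Poincar\'e duality, for $j>0$ the group
$H^2(\Sp_4(\Z),V_{j,j})$ vanishes if $j$ is odd, and has the dimension of the space
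of cusp forms of weight $2j+4$ for $\SL_2(\Z)$ if $j$ is even. It is thus zero for
$j=1,2,3$.

For the type $(2,0)$ there is nothing left to prove. Let $\M$ be of pencil type. We
claim that $\mathsf T_1$ vanishes on $U$, and may assume that $\varphi^{-1}(U)$ is
non-empty. There are only countably many possible torsion orders in the definition
of pencil type. So there is a smooth variety $B$, proper, surjective and
generically finite over $\varphi^{-1}(U)$, with a map to $\B|_U$ on which
$z_i=m_ip_1$ up to torsion. Proposition~\ref{prop:W} has no correction terms over
$U$. For $c\in V_{1,1}$ it gives $(m_1^2+m_2^2)\,p_1^*c=0$, which proves the claim.

By the Gysin sequence, $\mathsf T_1$ is the class of the preimage of $\Red$ with a
flat section of $V_{1,1}^*$ as coefficient. The monodromy along $\Red$ is
$\SL_2(\Z)^2$, which fixes only one line in $V_{1,1}^*$. This line is spanned by
$c\mapsto c\cdot([E_1]-2[E_2])$, whose value on $a$ is a constant multiple of
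$u_P$. So $\mathsf T_1|_{X_D}(a)$ is a multiple of $\sum u_P[P]$. It pairs to zero
with $\eta_1$ and $\eta_2$ by Lemmas~\ref{lem:red} and~\ref{lem:sums}.
\end{proof}

\section{The principal strata}\label{sec:principal}

In this section we compute the class of $T_D$ in the two remaining cases.

\begin{theorem}\label{thm:classes}
In $H^2(X_D)$ we have
\begin{align*}
[T_D]&=2\eta_1+4\eta_2-\frac14\sum_P(1-u_P)^2\,[P]&&\text{for }\Prym(1^4),\\
[T_D]&=\frac34\eta_1+\frac74\eta_2-\frac1{64}\sum_P(1+6u_P^2+u_P^4)\,[P]&&\text{for }\Prym(1^8).
\end{align*}
\end{theorem}

\begin{proof}
Let $\B_D$ be the restriction of $\B$ to $X_D$. The hyperelliptic curves have
measure zero in $\Prym(1^8)_D$. Indeed, on such a curve the product of $J$ and the
hyperelliptic involution is a translation with four fixed points. It exchanges two
of the four pairs of zeros, which imposes a linear relation on the relative periods.
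By Section~\ref{sec:abelprym} the open part of $\B_D$ where the curve is smooth and
the zeros are simple thus covers $\PP\M_D$, up to a null set, with degree $d^2$.

Pass to a smooth proper generically finite cover of $\B_D$ on which the $z_i$ are
morphisms, and put $N=\sum z_i^*a$. We have $p_i=2z_i$, and $a\wedge a=0$ gives
$N^d=d!\prod z_i^*a$. If $\omega$ had a multiple zero along a whole component of
$\B_D$, this form would vanish there. Hence
\begin{equation}\label{eq:TN}
[T_D]=\frac{4^d}{d^2\,d!}\,\pi_*N^d,
\end{equation}
where $\pi_*$ denotes the push-forward to $X_D$, divided by the degree of the cover.
The factor is $2$ for $d=2$ and $2/3$ for $d=4$.

We apply Proposition~\ref{prop:W} to $c=a$. We have $a\cdot\Xi=1$. Over $P$ we have
$a\cdot E_2=(1-u_P)/4$, and for $d=4$ also $a\cdot E_1=(1+u_P)/4$. The main term of
$N$ is $N_0=h+\eta_2/2$, and \eqref{eq:c1E} gives
\begin{equation}\label{eq:N0}
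\pi_*N_0^d=-c_1(\E)+\tfrac d2\eta_2=d\,\bigl(\tfrac12\eta_1+\eta_2\bigr).
\end{equation}
The correction terms are pullbacks of exceptional divisors of blowups of $\B_D$,
and we may assume that our cover dominates these blowups. Recall the following
rules \cite[Chapter~4]{Ful98}. If $R$ is a local complete intersection of
codimension $l$ with normal bundle $\mathcal N$ and exceptional divisor $G$, then
$G^j$ pushes forward to zero for $0<j<l$, and $G^l$ to $(-1)^{l-1}[R]$. For $l=3$
the class $G^4$ pushes forward to $c_1(\mathcal N)\cap[R]$.

\medskip
\emph{The case $d=2$.} By Lemmas~\ref{lem:double} and~\ref{lem:ideals} there are
four disjoint centers over each $P$, with ideals $(\tilde g,\varepsilon^2)$. Each
has codimension two, and its cycle pushes forward to $2[P]$. Its exceptional
divisor appears in $N$ with coefficient $-(1-u_P)/8$. Therefore
\[
\pi_*N^2=\eta_1+2\eta_2-\sum_P 4\cdot2\cdot\frac{(1-u_P)^2}{64}\,[P].
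\]

\medskip
\emph{The case $d=4$.} First blow up the sixteen sections $\sigma$. Let $G_0$ be
the total exceptional divisor and $N_1=N_0-G_0/4$. The line spanned by a theta
function of the principal polarization has class $-(\eta_1+\eta_2)/2$. Hence
$h=\eta_1+\eta_2$ on $\sigma$, and the normal bundle of $\sigma$ has first Chern
class $4h+c_1(\E)=2(\eta_1+\eta_2)$. With \eqref{eq:N0} we get
\[
\pi_*N_1^4=(2\eta_1+4\eta_2)-\frac{4\cdot16}{4^3}\Bigl(\eta_1+\frac32\eta_2\Bigr)
+\frac{16}{4^4}\cdot2(\eta_1+\eta_2)=\frac98\eta_1+\frac{21}8\eta_2 .
\]

On this blowup the ideal $(\alpha\varepsilon^2,\beta,\gamma)$ is the ideal of $G_0$
times a residual ideal. The latter is $(\varepsilon^2,\beta/\alpha,\gamma/\alpha)$
in the chart where $\alpha$ defines $G_0$, and it is trivial in the other two
charts. Together with case ii) of Lemma~\ref{lem:ideals} we obtain eight disjoint
centers $R$ over each $P$. They are the strict transforms of the eight lines, taken
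over the double curve $\{\varepsilon^2=0\}$. Denote their exceptional divisors by
$G_{P,i}^{\pm}$, $i=1,\dots,4$, with the sign $+$ if the double component is a
translate of $E_1$. Since $a\cdot\Theta=a\cdot E_1+a\cdot E_2=1/2$,
Proposition~\ref{prop:W} and Lemma~\ref{lem:ideals} give
\[
N=N_1-\sum_{P}\sum_{i,\pm}\frac{1\pm u_P}{8}\,G_{P,i}^\pm .
\]

Each $R$ has codimension three and multiplicity two. Each line has a normal bundle
of degree $2$ in $\PP^3$ and meets four of the sections. On its strict transform,
$N_1$ thus has degree $1-4/4=0$ and the normal bundle of $R$ has degree
$2-4\cdot2=-6$. Consequently $\pi_*\bigl(N_1(G^\pm_{P,i})^3\bigr)=0$ and
$\pi_*(G^\pm_{P,i})^4=-12[P]$, so that
\begin{align*}
\pi_*N^4&=\pi_*N_1^4-\frac{48}{8^4}\sum_P\bigl((1+u_P)^4+(1-u_P)^4\bigr)[P]\\
&=\frac98\eta_1+\frac{21}8\eta_2-\frac3{128}\sum_P(1+6u_P^2+u_P^4)[P].
\end{align*}
In both cases the theorem now follows from \eqref{eq:TN}.
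\end{proof}

\section{Collapsing saddle connections}\label{sec:collapse}

In this section we express Siegel--Veech constants through volumes of Prym families
with smaller $k$. The strategy is that of Eskin, Masur and Zorich \cite{EMZ03}. We
do not need to list the boundary loci or the combinatorial factors. We only need to
know that they are independent of $D$.

Let $\M$ be a Prym locus. An oriented saddle connection $s$ between zeros has a
class $[s]\in H_1^-(X,Z;\Q)$, and $s$ is movable exactly if $[s]$ is not an absolute
class. Let $\G=\G(s)$ be the union of the saddle connections whose class is
proportional to $[s]$. They are parallel, so $\G$ is an embedded $J$-invariant
graph. The \emph{configuration} of $s$ is the homeomorphism type of $(X,J,Z,\G,s)$
together with the cone angles and the angles between the edges. The constant
$c_\CC$ is defined by requiring that a surface of area one has on average
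$c_\CC\,\pi R^2$ saddle connections with configuration $\CC$ and length at most $R$.

\begin{prop}\label{prop:collapse}
Let $\M$ have type $(n,k)$ and let $\CC$ be a configuration of movable saddle
connections. There are finitely many Prym families $\M^{(j)}$ of type $(n,k-1)$ and
constants $q_j$ such that for all $(D,r)$
\[
c_\CC(\M_D)\vol(\M_D)=\sum_j q_j\vol(\M^{(j)}_D).
\]
If $\M=\Prym(1^4)$, the $\M^{(j)}$ are of pencil type.
\end{prop}

\begin{proof}
We equip the set of pairs $(X,s)$ with $X\in\M_D$ and $s$ of configuration $\CC$
with the measure $\mu$.

\emph{Generic pairs.} For almost every pair, each saddle connection $s'$ parallel
to $s$ lies in $\G$. To see this, suppose that the holomorphic function
$\hol(s')/\hol(s)$ is real on a set of positive measure. Then it is a constant $q$.
Varying the $\zeta_i$ shows that $q$ is rational and that $[s']-q[s]$ is an absolute
class. This class is zero by \eqref{eq:injective}.

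\emph{Rescaling $s$.} The class of a closed path in $\G$ is absolute and
proportional to $[s]$, so it is zero. Hence $\omega$ has a primitive on each
component of $\G$. We normalize it to have mean zero on the vertices and write its
value at a vertex $x$ as $\rho(x)\hol(s)$. Extended by zero, $\rho$ is a
$J$-anti-invariant function $Z\to\Q$ that depends only on $\CC$. We regard it as a
relative cohomology class and consider the deformation $X_t$ with periods
\[
[\omega]+(t-1)\hol(s)\,\rho .
\]
Up to a rotation this is a real Rel deformation. Such a deformation exists as long
as no saddle connection in the direction of $s$ shrinks to a point, and it
preserves the set of saddle connections in that direction
\cite[Section~6]{BSW22}. For a generic pair all their lengths are multiplied by $t$.
We obtain an action of $\R_{>0}$ on generic pairs. It preserves the absolute
periods and multiplies $\hol(s)$ by $t$ and $\mu$ by $t^2$.

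\emph{The limit.} Enlarge $\G$ by sufficiently long initial segments of the other
separatrices parallel to $s$. For $t\le1$ the surface $X_t$ is obtained by cutting
along this graph and regluing. The same construction for $t=0$ collapses each
component of $\G$ to a point. Separating the sheets at these points gives a possibly
disconnected flat surface $X'$. We mark the resulting points and the remaining
zeros, and call this set $Z'$.

The surfaces $X_t$ and $X'$ differ only along slits of length $O(t)$. For small $t$
we thus recover $X_t$ from $X'$ and $w=t\hol(s)$ as follows. We remove small discs
around $Z'$ and insert branched covers of a disc, in which a zero $x$ lies over
$\rho(x)w$. This surgery is possible whenever $|w|$ is less than a fixed multiple
of the length of the shortest saddle connection of $X'$. It involves finitely many
combinatorial choices, which can be transported along paths. So the pairs of
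configuration $\CC$ in $\M$ obtained in this way form a finite covering
$\mathcal U$ of the space of such $(X',w)$.

\emph{The boundary families.} We have $H^1(X',Z')=H^1(X,\G\cup Z)$, and the
anti-invariant part of this space is the annihilator of $[s]$ in $H^1_-(X,Z)$. It
maps onto $H^1_-(X')$ and, since $[s]$ is not absolute, also onto $H^1_-(X)$. Both
maps respect cup products, so both targets are its quotient by the radical. This
gives a symplectic isomorphism $H^1_-(X')\cong H^1_-(X)$ that is defined over $\Q$
and preserves $[\omega]$. We use it to transport $\Lambda$. The surfaces $X'$ with
these lattices form finitely many Prym families $\M^{(j)}$ of type $(n,k-1)$, and
$X\in\M_D$ if and only if $X'\in\M^{(j)}_D$. On $\mathcal U$, the passage from the
$\zeta_i$ to $w$ and the relative periods of $X'$ is a rational linear change of
coordinates that does not involve $D$.

\emph{The volume.} Let $S_R$ be the set of pairs over $\M_D$ with $\Area\le1$ and
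$|\hol(s)|^2\le R^2\Area$. By definition $\mu(S_1)$ is a constant multiple of
$c_\CC(\M_D)\vol(\M_D)$. Every generic pair enters $\mathcal U$ as $t\to0$ and stays
there. Rescaling by $t=R$ and dominated convergence give
\[
\mu(S_1)=\lim_{R\to0}R^{-2}\mu(S_R\cap\mathcal U).
\]
In the coordinates $(X',w)$ the right side is a linear combination of the integrals
of $\pi\Area$ over $\{\Area\le1\}\subset\M^{(j)}_D$. The coefficients are covering
degrees times Jacobians. By homogeneity these integrals are constant multiples of
$\vol(\M^{(j)}_D)$, which proves the formula.

\emph{Pencil type.} Let $\M=\Prym(1^4)$. Fix $X'$ and let $w\to0$. The curves $X$
degenerate to a stable curve that has the components of $X'$ among its components.
As $X'$ carries all of the anti-invariant cohomology, the anti-invariant one-forms
converge to those of $X'$, together with their absolute and relative periods. Modulo
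$[s]$ and absolute classes, $\gamma_1$ and $\gamma_2$ are rational multiples, not
both zero, of the relative class of $X'$. The limits of the zeros $z_1,z_2$ are
therefore rational multiples of the point $p_1$ of $X'$, up to torsion. If $X'$ lies
over $U$, then $W$ is finite and flat near any limit of the curves $X$ in $\B$. Its
fiber at such a limit consists of the limits of $\pm z_1,\pm z_2$.
\end{proof}

\section{Volumes, Lyapunov exponents and Siegel--Veech constants}\label{sec:final}

We can now prove the results stated in the introduction. The constants left open
in Theorem~\ref{thm:proportional} are determined by the following limits.

\begin{prop}\label{prop:limit}
For every Prym locus $\M$, as $D\to\infty$,
\[
\frac{\vol(\M_D)}{\chi(X_D)}\to\frac{C_n}{\pi^2}\vol(\M),\qquad
\lambda(\M_D)\to\lambda(\M),\qquad c_\CC(\M_D)\to c_\CC(\M).
\]
\end{prop}

\begin{proof}
An affine invariant submanifold of $\M$ that contains components of $\M_D$ for two
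different $D$ has rank two and contains all the $\zeta_i$-directions, so it is $\M$.
By \cite{EMM15} the probability measures on the area one loci of the $\M_D$
therefore converge to that of $\M$. By the Kontsevich--Forni formula, $1+\lambda$ is
the integral of a bounded continuous function on $\M$ \cite{FMZ14}. This gives the
second limit. The third is Dozier's theorem \cite[Theorem~1.1]{Doz19}. Its proof
shows that Siegel--Veech transforms are uniformly integrable over all invariant
probability measures. It applies to $\CC$ because the transform is continuous at
every surface whose parallel saddle connections have proportional classes, hence
almost everywhere on $\M$.

For the first limit let $\widetilde\M$ be the space of surfaces of area one in $\M$
together with a symplectic basis of $H$ that begins with the pair
$\operatorname{Re}\omega,\operatorname{Im}\omega$. It is an $\SL_2(\R)$-bundle over
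the area one locus. Remembering only the basis gives a map to
$\Gamma\backslash\Sp_4(\R)$. In period coordinates this is a projection with fiber
$\C^k$, and the natural measure on $\widetilde\M$ is Haar measure times Lebesgue
measure. The part $\widetilde\M_D$ over $\M_D$ is the preimage of a finite union of
closed orbits of $\SL_2(\R)^2$, whose total volume is an absolute constant times
$\chi(X_D)$. Its measure is the Haar measure of these orbits times the same Lebesgue
measure.

The subgroup $\SL_2(\R)^2$ is a maximal connected subgroup with finite centralizer,
so these orbits equidistribute \cite{MS95,EMV09}. Apply this to the fiber integral
of a function $f\in C_c(\widetilde\M)$. We get
\[
\frac1{\chi(X_D)}\int_{\widetilde\M_D}f\ \longrightarrow\
\frac{C}{\operatorname{covol}(\Gamma)}\int_{\widetilde\M}f
\]
with an absolute constant $C$. On the other hand,
$\vol(\M_D)^{-1}\int_{\widetilde\M_D}f$ tends to $\vol(\M)^{-1}\int_{\widetilde\M}f$
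by the first paragraph. So $\vol(\M_D)/\chi(X_D)$ tends to
$C\vol(\M)/\operatorname{covol}(\Gamma)$.

We find the constant from $\M=\Omega\M_2(2)$, where $\PP\M_D$ is the Weierstrass
curve $W_D$. Here $\vol(\M)=\pi^4/120$, and
$\vol(\M_D)=-2\pi^2\chi(W_D)=9\pi^2\chi(X_D)$ by \cite{Bai07}. Hence $C_1=1080$. The
groups $\Gamma$ for $n=1$ and $n=2$ contain the Klingen congruence subgroup of level
two with index $15$ and $3$, respectively. So the covolume is five times larger for
$n=2$, and $C_2=216$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvarying}]
Theorem~\ref{thm:proportional} applies to $\M$. By
Proposition~\ref{prop:integrals} the numbers $\vol(\M_D)/\chi(X_D)$ and
$\lambda(\M_D)$ do not depend on $(D,r)$, so they equal their limits in
Proposition~\ref{prop:limit}. The formulas of Eskin, Kontsevich and Zorich
\cite[Theorems~1 and~2]{EKZ14} hold for all affine invariant submanifolds by
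\cite{AMY13}. They express $c_{\rm area}$ as an affine function of $\lambda$ whose
coefficients depend only on the stratum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:principal}]
We pair the classes in Theorem~\ref{thm:classes} with $\eta_1$ and $\eta_2$, using
Lemma~\ref{lem:red}. For $\Prym(1^4)$, where $\av u=0$, the results are
$\chi(X_D)/8$ times
\[
4-\tfrac12\bigl(1+\av{u^2}\bigr)\qquad\text{and}\qquad 2-\tfrac12\bigl(1+\av{u^2}\bigr).
\]
For $\Prym(1^8)$, where $\av{u^2}=1/5$, they are $\chi(X_D)/8$ times
\[
\tfrac74-\tfrac1{64}\bigl(11+5\av{u^4}\bigr)\qquad\text{and}\qquad
\tfrac34-\tfrac1{64}\bigl(11+5\av{u^4}\bigr).
\]
Proposition~\ref{prop:integrals} gives the stated formulas.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delta}]
By Lemma~\ref{lem:sums} we have $5\av{u^4}=\frac37-\delta(D)/(315D^2\chi(X_D))$.
This gives the volume, and
\[
\lambda(\M_D)=\frac{11520\,D^2\chi(X_D)+\delta(D)}{31680\,D^2\chi(X_D)+\delta(D)}\,.
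\]
Hecke's bound $\delta(D)=O(D^{13/4})$ and $\chi(X_D)\gg D^{3/2}$ show that the limit
is $4/11$. This value is attained exactly if $\delta(D)=0$. By \cite{KZ81},
$\delta(D)^2$ is a non-zero constant times $D^{11/2}L(\Delta\otimes\chi_D,6)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SV}]
Theorem~\ref{thm:proportional} applies to all the families $\M^{(j)}$ of
Proposition~\ref{prop:collapse}, also when $\M$ is one of the two principal strata.
So $c_\CC(\M_D)\vol(\M_D)/\chi(X_D)$ does not depend on $(D,r)$. It equals its
limit, which is given by Proposition~\ref{prop:limit}.
\end{proof}

\appendix
\section{Invariants for small discriminants}

The following values are computed from Theorem~\ref{thm:principal}.

\begin{center}
\begin{tabular}{|c|c|c|c||c|c|c|c|}
\hline
\multicolumn{4}{|c||}{$\Prym(1^4)$}&\multicolumn{4}{c|}{$\Prym(1^8)$}\\ \hline
$D$&$\chi(X_D)$&$\vol/\pi^2$&$\lambda$&$D$&$\chi(X_D)$&$\vol/\pi^2$&$\lambda$\\ \hline
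8&1/6&7/12&3/7&5&1/15&21/200&23/63\\
12&1/3&10/9&2/5&8&1/6&67/256&73/201\\
17&2/3&116/51&12/29&12&1/3&151/288&55/151\\
20&1&17/5&7/17&13&1/3&2123/4056&771/2123\\
24&1&61/18&25/61&17&2/3&1211/1156&1321/3633\\
28&4/3&32/7&5/12&20&2/3&419/400&457/1257\\ \hline
\end{tabular}
\end{center}

\end{document}
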